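\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\SB}{SB}
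\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}

\title{Almost all moduli spaces of plane point sets are rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The moduli space of $n$ unordered points on the projective line is rational for every $n$, by theorems of Katsylo and Bogomolov. We take up the same question for points in the projective plane. We prove that the moduli space of $n$ unordered points in $\PP^2$ is rational for all but $O(\sqrt X\log^2X)$ of the integers $n\le X$. By association, the same holds for $n$ points in $\PP^{n-4}$. The proof uses resolutions by exceptional bundles, Kronecker modules, and Severi--Brauer varieties.
\end{abstract}

\maketitle

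\section{Introduction}

\subsection{Some history}
Classifying finite sets of points up to projective equivalence is among the oldest tasks of invariant theory. On the line it is the theory of binary forms. In higher dimensions it was developed by Coble \cite{Co}, and later by Dolgachev and Ortland \cite{DO}.

If the points are labeled, the birational classification is immediate. In the plane, for instance, we move the first four points to the standard frame and use the coordinates of the others as parameters. This is no longer possible once the labels are forgotten. Write
\[
\cM_n:=\Sym^n(\PP^2)/\PGL_3
\]
for the moduli space of $n$ unordered points in the complex projective plane, considered up to birational equivalence.

\begin{question}\label{q:main}
Is $\cM_n$ rational?
\end{question}

In other words, we ask whether a general set of $n$ points is determined, up to projective equivalence, by $2n-8$ algebraically independent rational invariants.

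\subsection{Main results}
We answer Question \ref{q:main} for almost every $n$.

\begin{theorem}\label{thm:density}
The moduli space $\cM_n$ is rational for all but $O(\sqrt X\log^2X)$ of the integers $n\le X$. In particular, it is rational for a set of $n$ of density one.
\end{theorem}

This comes from an explicit numerical criterion, Theorem \ref{thm:criterion}. Its simplest instance already covers two thirds of the integers.

\begin{theorem}\label{thm:explicit}
If $d\ge128$ and $1\le\left|n-\binom{d+2}{2}\right|\le d/3$, then $\cM_n$ is rational.
\end{theorem}

Association, or the Gale transform, birationally identifies the moduli spaces of $n$ labeled points in $\PP^2$ and in $\PP^{n-4}$, compatibly with relabeling \cite[Chapter III]{DO}. So we obtain the following.

\begin{corollary}
For the same values of $n$, the moduli space of $n$ unordered points in $\PP^{n-4}$ is rational.
\end{corollary}

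\begin{remark}
We do not settle Question \ref{q:main} for every $n$. Our method says nothing about small $n$, nor about a sparse infinite set that contains the triangular numbers. We return to these cases in Section \ref{sec:questions}.
\end{remark}

\subsection{What was known}
On the line, rationality holds for every number of points, by the work of Katsylo and Bogomolov \cite{Ka1,BK}. One generalization of this theorem views a set of points on a line as a hypersurface. In that direction, Shepherd-Barron \cite{ShB} and Katsylo proved that the moduli space of plane curves is rational for degrees in certain congruence classes, and B\"ohning and Graf von Bothmer \cite{BB} proved it for all large degrees.

Much less is known about the other generalization, to points in the plane. The space $\cM_5$ is rational by association with five points on a line, and Katsylo \cite{Ka2} treated seven points; see also the survey \cite{Bo}. We know of no earlier result giving the rationality of $\cM_n$ for infinitely many $n$.

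Stable rationality is far easier. The variety $\Sym^n(\PP^2)$ is rational \cite{Ma}, and for $n\ge5$ prime to $3$ it is birational to $\cM_n\times\PGL_3$. The difficulty lies in removing the extra variables.

\subsection{The approach}
Since \cite{BK}, a standard way to remove extra variables has been to find a fibration with large linear fibers over a stably rational base. Our fibration comes from the work of Huizenga \cite{Hu} and Coskun--Huizenga--Woolf \cite{CHW} on interpolation for vector bundles. They attach a Kronecker module to a general set of points, and the point sets with a given module form a Grassmannian.

After dividing by $\PGL_3$, two problems remain. The Grassmannian is twisted by a Brauer class, and the base is not known to be stably rational. We deal with both by proving that certain small Severi--Brauer varieties over the base have rational total space. To do so, we shrink the Kronecker module three dimensions at a time. This induction is in the spirit of King--Schofield \cite{KS} and Schofield \cite{Sc}, but every step of it respects the action of $\SL_3$.

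\subsection{Overview}
Section \ref{sec:background} fixes notation and recalls the results we use. In Section \ref{sec:criterion} we state the numerical criterion and deduce Theorems \ref{thm:density} and \ref{thm:explicit}. Section \ref{sec:reduction} reduces the criterion to a statement about Kronecker modules, which is proved in Sections \ref{sec:SB} and \ref{sec:free}. Section \ref{sec:questions} lists some open questions.

\section{Background and notation}\label{sec:background}

\subsection{Conventions}
We work over $\C$, and we put $V:=\C^3$ and $\SL_3:=\SL(V)$. The symbol $\sim$ denotes birational equivalence. If an algebraic group $G$ acts on an irreducible variety $Y$, then $Y/G$ is any variety with function field $\C(Y)^G$. A variety over a finitely generated field $K\supset\C$ is \emph{rational over $\C$} if its function field is purely transcendental over $\C$.

We use the \emph{no-name lemma} \cite{BK,Bo}: if a reductive group $G$ acts generically freely on $Y$, and $\cE$ is a $G$-equivariant vector bundle of rank $e$ on $Y$, then $\cE/G\sim(Y/G)\times\Aff^e$.

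\subsection{Twisted Grassmannians}
Let $\cA$ be a central simple algebra of degree $h$ over a field $K\supset\C$. We write $\SB_k(\cA)$ for the associated twisted form of the Grassmannian $\Gr(k,h)$. We call $\SB_1(\cA)$ the Severi--Brauer variety of \emph{degree} $h$ and \emph{class} $[\cA]\in\Br K$. The following facts are standard; see \cite{Bl} for the first two.

\begin{lemma}\label{lem:twisted}\leavevmode
\begin{enumerate}
\item If $\cA'$ is Brauer equivalent to $\cA$ and has degree $h'$ with $k\le h'\le h$, then $\SB_k(\cA)\sim\SB_k(\cA')\times\Aff^{k(h-h')}$ over $K$.
\item The variety $\SB_k(\cA)$ has a $K$-point if and only if $\ind\cA$ divides $k$. In that case it is $K$-rational.
\item We have $\SB_1(\cA)\sim\SB_1(\cA^{\mathrm{op}})$ over $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), write $\cA'=e\cA e$ with $e$ idempotent. Over $\overline K$ we have $\cA=\End(H)$, and $e$ gives a decomposition $H=H'\oplus H''$. The $k$-planes meeting $H''$ trivially form a vector bundle over $\Gr(k,H')$, and this structure is defined over $K$.

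For (2), a $K$-point is a right ideal of reduced dimension $k$, and one exists exactly when $\ind\cA\mid k$. Rationality then follows from (1) with $h'=k$.

For (3), the line bundle $\cO(1,1)$ on the product of the two varieties is defined over $K$. The zero locus of $h-1$ general sections is the graph of a birational map.
\end{proof}

\subsection{Kronecker triples}

\begin{definition}
A \emph{Kronecker triple} $\tau=(M,x,y)$ consists of positive integers $x,y$ and a representation $M$ of $\SL_3$ on which each central element $\zeta\in\mu_3$ acts by $\zeta^w$, for a fixed $w\not\equiv0\pmod 3$. We require $N:=\dim M\ge3$. Put
\[
A:=\C^x,\qquad B:=\C^y,\qquad R:=M\otimes A^\vee\otimes B,\qquad D:=Nxy-x^2-y^2 .
\]
The group $\Gamma:=\GL(A)\times\GL(B)\times\SL_3$ acts on $R$, and the central subgroup
\[
Z:=\{(\lambda,\lambda\zeta^{-w},\zeta):\lambda\in\C^\times,\ \zeta\in\mu_3\}
\]
acts trivially. We call $\tau$ \emph{free} if $\Gamma/Z$ acts generically freely on $R$. We call it \emph{reduced} if $2x\le Ny$ and $2y\le Nx$.
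\end{definition}

We write $(i,j)\in\Z\times\Z/3$ for the character $\lambda^i\zeta^j$ of $Z$, and call this character \emph{primitive} if $i=\pm1$. A $\Gamma$-equivariant vector bundle on a dense open subset of $R$ has \emph{weight} $\theta$ if $Z$ acts on its fibers by the character $\theta$. Thus $A$, $B$ and $V$ have weights $(1,0)$, $(1,-w)$ and $(0,1)$.

Suppose $\tau$ is free, and let $K:=\C(R)^\Gamma$. If $\cH$ has weight $\theta$, then $\End\cH$ descends to a central simple $K$-algebra $\cA_\cH$, and
\begin{equation}\label{eq:descent}
\Gr(k,\cH)/\Gamma\sim\SB_k(\cA_\cH).
\end{equation}
If $\theta$ is primitive, then $Z$ acts on the fibers through all scalars. So the total space of $\cH$ satisfies
\begin{equation}\label{eq:descent1}
\cH/\Gamma\sim\SB_1(\cA_\cH).
\end{equation}
Bundles of weight zero descend to $K$. Hence the class $\beta(\theta):=[\cA_\cH]$ depends only on $\theta$, and is additive in $\theta$. We have
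\begin{equation}\label{eq:index}
\ind\beta(1,0)\mid x,\quad \ind\beta(1,-w)\mid y,\quad \ind\beta(0,j)\mid3,\quad \ind\beta(\pm1,j)\mid3\gcd(x,y).
\end{equation}
The last relation holds because each weight $(1,j)$ is obtained from $A$, and also from $B$, by tensoring with $V$, $V^\vee$ or the trivial representation of dimension three.

\subsection{Resolutions of general point sets}
We recall some facts about exceptional bundles on $\PP^2$ from \cite{DLP,Dr}. An exceptional bundle is stable, is $\SL_3$-equivariant, and is determined by its slope. Let $E_\gamma$ be the one of slope $\gamma$, and let $r$ be its rank. Then
\[
\chi(E_\gamma)=\tfrac r2\left(\gamma^2+3\gamma+1+r^{-2}\right).
\]
The equation $\chi(E_\gamma,E_\gamma)=1$ gives $c_1(E_\gamma)^2\equiv-1\pmod r$, so $r$ is prime to $3$. Let $\varepsilon$ be the smaller root of $\varepsilon(3-\varepsilon)=r^{-2}$. Then $\varepsilon\le(3-\sqrt5)/2<0.4$, and the intervals $I_\gamma:=(\gamma-\varepsilon,\gamma+\varepsilon)$ are pairwise disjoint.

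Up to sign and integer translation, exceptional slopes correspond to Markov triples, the rank being the largest entry \cite{Ru}. By Zagier's count of such triples \cite{Za},
\begin{equation}\label{eq:zagier}
\text{a unit interval contains $O(\log^2T)$ exceptional slopes of rank at most $T$.}
\end{equation}

Let $t_n$ be the positive root of $t^2+3t+1=2n$. The next theorem generalizes Gaeta's resolution of the ideal of general points.

\begin{theorem}[{Huizenga \cite{Hu}; Coskun--Huizenga--Woolf \cite[Sections 3--5]{CHW}}]\label{thm:CHW}
Let $n\ge2$, and let $\cI$ be the ideal sheaf of $n$ general points of $\PP^2$. There is a unique exceptional slope $\gamma$ with $t_n\in I_\gamma$. Let $r$ be its rank, and put
\[
c:=\chi(E_\gamma\otimes\cI),\qquad F_0:=E_\gamma^\vee(-3),\qquad F_3:=E_\gamma^\vee .
\]
There are exceptional bundles $F_1,F_2$ with $\dim\Hom(F_1,F_2)=3r$ such that $(F_0,F_1,F_2)$ and $(F_1,F_2,F_3)$ are strong exceptional collections. There are integers $x,y\ge0$ and a resolution
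\begin{align}
0\to F_1^{\,x}\to F_2^{\,y}\oplus F_3^{\,c}\to\cI\to0&\qquad\text{if }c\ge0,\label{eq:res+}\\
0\to F_0^{\,|c|}\oplus F_1^{\,x}\to F_2^{\,y}\to\cI\to0&\qquad\text{if }c<0.\label{eq:res-}
\end{align}
\end{theorem}

In the notation of those papers, $\gamma=\alpha.\beta$, $F_1=E_{-\alpha-3}$ and $F_2=E_{-\beta}$.

\section{A numerical criterion}\label{sec:criterion}

From now on we assume $n\ge17$, which ensures $\gamma\ge4$. We keep the notation of Theorem \ref{thm:CHW}, so that
\begin{equation}\label{eq:c}
c=\tfrac r2\left(\gamma^2+3\gamma+1+r^{-2}-2n\right).
\end{equation}
Define
\begin{equation}\label{eq:hD}
h:=\begin{cases}3r\gamma&\text{if }c\ge0,\\ 3r(\gamma+3)&\text{if }c<0,\end{cases}
\qquad\qquad D:=2n-1-|c|\,(h-|c|).
\end{equation}
We will see that the Hilbert scheme of $n$ points is birationally a family of Grassmannians $\Gr(|c|,h)$ over a base of dimension $D+1$. The criterion asks that the fibers not be points and that the base not be too small.

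\begin{theorem}\label{thm:criterion}
If $c\ne0$ and $D\ge1800\,r^2$, then $\cM_n$ is rational.
\end{theorem}

\begin{example}
Let $n=\binom{d+2}2-2$ with $d$ large. Then $\gamma=d$ and $c=2$, and \eqref{eq:res+} reads
\[
0\to\cO(-d-2)^{d-1}\to\cO(-d-1)^{d-2}\oplus\cO(-d)^2\to\cI\to0 .
\]
The points lie on a pencil of curves of degree $d$, which has $\binom{d-1}2$ further base points. Conversely, these residual points lie on a $3d$-dimensional space of forms of degree $d$, and each general pencil in this space gives back $n$ points. So the fibers are copies of $\Gr(2,3d)$. The residual points are cut out by the maximal minors of the linear part of the resolution, and it is this linear part that makes sense for every $n$.
\end{example}

To apply the criterion, we need to know how $c$ and $D$ vary with $n$.

\begin{lemma}\label{lem:numerics}
Fix $\gamma\ge4$. Regard $n$ as a real variable with $t_n\in I_\gamma$, and define $c,h,D$ by \eqref{eq:c} and \eqref{eq:hD}.
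\begin{enumerate}
\item The number $c$ ranges over the interval $(-c_-,c_+)$, where
\[
c_+=r\varepsilon(\gamma+3-\varepsilon),\qquad c_-=r\varepsilon(\gamma+\varepsilon).
\]
In particular, $|c|\le 3r\gamma/4\le h/4$.
\item For either sign of $c$, the number $D$ is a strictly decreasing function of $|c|$, and
\[
D\ge\tfrac32r\gamma\,(c_\pm-|c|)>0,
\]
where $\pm$ is the sign of $c$.
\item If $|c|\ge1$ then $D\le\gamma^2$, with strict inequality if $|c|>1$.
\item If $n$ is an integer, then $D=3rxy-x^2-y^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), substitute $2n=t^2+3t+1$ with $t=\gamma\mp\varepsilon$ in \eqref{eq:c}, and use $r^{-2}=\varepsilon(3-\varepsilon)$. The bound follows from $0.4(\gamma+3)\le 3\gamma/4$.

For (2), note that
\[
D=\gamma^2+3\gamma+r^{-2}-2c/r-|c|\,(h-|c|).
\]
By (1), the derivative of $D$ with respect to $|c|$ is at most $-\frac32r\gamma$ for either sign of $c$. So it is enough to see that $D$ vanishes at both ends of the interval. We have
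\[
3r\gamma-c_+=r(3-\varepsilon)(\gamma-\varepsilon),\qquad 3r(\gamma+3)-c_-=r(3-\varepsilon)(\gamma+3+\varepsilon).
\]
Hence $|c|(h-|c|)=t(t+3)=2n-1$ at $t=\gamma\mp\varepsilon$, as needed.

For (3), the values of $D$ at $c=1$ and $c=-1$ are
\[
\gamma^2-3\gamma(r-1)+(1-r^{-1})^2\qquad\text{and}\qquad \gamma^2+3\gamma-3r(\gamma+3)+(1+r^{-1})^2.
\]
Both are at most $\gamma^2$, and we conclude by (2).

For (4), put $v:=y[F_2]-x[F_1]$, so that $\chi(v,v)=x^2+y^2-3rxy$. If $c\ge0$, then $[\cI]=v+c[F_3]$ and $\chi(F_3,v)=0$, while
\begin{equation}\label{eq:h+}
-\chi(v,F_3)=c-\chi(\cI,F_3)=\chi(E_\gamma)-\chi(E_{-\gamma})=h.
\end{equation}
If $c<0$, then $[\cI]=v-|c|[F_0]$ and $\chi(v,F_0)=0$, while
\begin{equation}\label{eq:h-}
\chi(F_0,v)=\chi(F_0,\cI)-c=\chi(E_{\gamma+3})-\chi(E_\gamma)=h.
\end{equation}
In both cases $1-2n=\chi(\cI,\cI)=\chi(v,v)-|c|h+c^2$, which is the claim.
\end{proof}

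\begin{proof}[Proof of Theorem \ref{thm:explicit}, assuming Theorem \ref{thm:criterion}]
Take $\gamma=d$. Then $r=1$, $\varepsilon>1/3$, and \eqref{eq:c} gives $c=\binom{d+2}2-n$. By Lemma \ref{lem:numerics}(1), the condition $|c|\le d/3$ places $t_n$ in $I_d$. The values of $D$ at $c=d/3$ and $c=-d/3$ are $d^2/9+7d/3+1$ and $d^2/9+2d/3+1$. So $D>d^2/9>1800$ throughout our range.
\end{proof}

For the count we need one more numerical fact, which will be used again in Section \ref{sec:SB}.

\begin{lemma}\label{lem:reduced}
Let $N\ge3$, and let $x,y$ be nonnegative integers with $D:=Nxy-x^2-y^2>0$. By exchanging the two entries, and by replacing $y$ with $Nx-y$ when $2y>Nx$, we reach a pair of positive integers with the same $D$ that satisfies $2x\le Ny$ and $2y\le Nx$. Neither move increases the larger entry. For such a pair, with $z:=\min(x,y)$, we have
\begin{equation}\label{eq:reduced}
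Nxy/6\le D\qquad\text{and}\qquad z^2\le D\le N^2z^2/4 .
\end{equation}
\end{lemma}

\begin{proof}
Since $D=y(Nx-y)-x^2>0$, the integers $x$, $y$ and $Nx-y$ are positive. So the second move preserves $D$ and decreases $y$, and the process stops. For the final pair, say $x\le y$. Then $x^2\le Nxy/3$ and $y^2\le Nxy/2$, which gives the first inequality. The other two follow from $D-(N-2)x^2=(y-x)(Nx-x-y)\ge0$ and $y(Nx-y)\le N^2x^2/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}, assuming Theorem \ref{thm:criterion}]
Only finitely many $n$ have $\gamma\le1200$, so fix $\gamma>1200$. Consecutive integers $n$ give values of $c$ that differ by $r$. If $D<1800r^2$, then Lemma \ref{lem:numerics}(2) gives $0<c_\pm-|c|<r$, and this happens for at most one $n$ for each sign of $c$. At most one further $n$ has $c=0$. So the criterion fails for at most three integers $n$ with $t_n\in I_\gamma$.

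Now let $n\le X$. Then $\gamma\le\sqrt{2X}+1$. Lemmas \ref{lem:numerics} and \ref{lem:reduced}, with $N=3r$, give $r\le2D<4X$. By \eqref{eq:zagier}, there are $O(\sqrt X\log^2X)$ such slopes $\gamma$.
\end{proof}

\section{From point sets to Kronecker modules}\label{sec:reduction}

We prove Theorem \ref{thm:criterion} from the top down. It rests on two propositions. The first identifies $\cM_n$ with a twisted Grassmannian.

\begin{proposition}\label{prop:fibration}
Suppose $c\neq0$, and put $M:=\Hom(F_1,F_2)$. Then $(M,x,y)$ is a Kronecker triple, and $\gcd(c,x,y)=1$. There is a $\Gamma$-equivariant vector bundle $\cH$ on a dense open subset of $R$, of rank $h$ and primitive weight, such that
\[
\cM_n\sim\Gr(|c|,\cH)/\Gamma .
\]
\end{proposition}

The second supplies rational splitting varieties of small dimension.

\begin{proposition}\label{prop:SB}
Let $\tau$ be a Kronecker triple with $D\ge200N^2$. Then $\tau$ is free. For every primitive character $\theta$, there is a Severi--Brauer variety over $K$, of class $\beta(\theta)$ and degree at most $3\sqrt D$, which is rational over $\C$.
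\end{proposition}

\subsection*{Idea of the proof of Theorem \ref{thm:criterion}}
We split off a large affine space from the twisted Grassmannian. We then trade part of this affine space for the Severi--Brauer variety of Proposition \ref{prop:SB}, over which the remaining twisted factor becomes rational.

\begin{proof}[Proof of Theorem \ref{thm:criterion}, assuming Propositions \ref{prop:fibration} and \ref{prop:SB}]
Put $k:=|c|$. By Lemma \ref{lem:numerics}(4), the two meanings of $D$ agree. Since $N=3r$, Proposition \ref{prop:SB} applies. By \eqref{eq:descent}, we have $\cM_n\sim\SB_k(\cA)$, where $\cA$ has degree $h$ and class $\pm\beta(1,j_0)$ for some $j_0$. By Lemma \ref{lem:numerics}(3),
\begin{equation}\label{eq:room}
3\sqrt D\le3\gamma\le h .
\end{equation}

If $k=1$, then Lemma \ref{lem:twisted}(1) and \eqref{eq:room} show that $\SB_1(\cA)$ is birational to the product of an affine space and the variety given by Proposition \ref{prop:SB}. So we may assume $k\ge2$.

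\smallskip
\noindent\emph{Step 1: splitting off an affine space.}
Let $i:=\ind\cA$. Since $\gcd(x,y)^2$ divides $D$, relation \eqref{eq:index} gives $i\le3\sqrt D$. The first inequality of \eqref{eq:room} is strict because $k\ge2$. So $i$ is a proper divisor of $h$, and $i\le h/2$.

Let $h'$ be the least multiple of $i$ with $h'\ge k$. Either $h'=i$ or $h'<2k$. As $k\le h/4$, we have $h'\le h/2$ in both cases. Let $\cA'$ be the algebra of degree $h'$ in the class of $\cA$, and put $W:=\SB_k(\cA')$. By Lemma \ref{lem:twisted}(1),
\begin{equation}\label{eq:ruling}
\cM_n\sim W\times\Aff^{k(h-h')},\qquad k(h-h')\ge h\ge3\sqrt D .
\end{equation}

\smallskip
\noindent\emph{Step 2: choosing a Brauer class.}
We claim that there is a $j\in\Z/3$ such that
\begin{enumerate}
\item[(a)] the field $K(W)$ splits $\beta(1,j)$, and
\item[(b)] over any field that splits $\beta(1,j)$, the index of $\cA$ divides $k$.
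\end{enumerate}
By Lemma \ref{lem:twisted}(2), we have $k\,\beta(1,j_0)=0$ over $K(W)$.

Suppose first that $3\nmid k$, and take $j=j_0$. Over $K(W)$ the class $\beta(1,j_0)$ is killed by $k$ and by $3\gcd(x,y)$. These integers are coprime, so (a) holds. Property (b) is clear.

Suppose next that $3\mid k$. Choose integers with $a_0k+a_1x+a_2y=1$, and define $j$ by
\[
(1,j)=a_0k\,(1,j_0)+a_1x\,(1,0)+a_2y\,(1,-w).
\]
Then (a) follows from \eqref{eq:index}. Over a field that splits $\beta(1,j)$, the class of $\cA$ is $\pm\beta(0,j_0-j)$. Its index divides $3$, and hence divides $k$. This proves (b).

\smallskip
\noindent\emph{Step 3: trading factors.}
Let $Y$ be the Severi--Brauer variety of class $\beta(1,j)$ given by Proposition \ref{prop:SB}, and let $m\le3\sqrt D$ be its degree. By (a), (b) and Lemma \ref{lem:twisted}(2),
\[
W\times\Aff^{m-1}\sim W\times_KY\sim Y\times\Aff^{\dim W}.
\]
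The right side is rational over $\C$. By \eqref{eq:ruling}, so is $\cM_n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fibration}]
The integers $x$ and $y$ are positive because $D>0$. Taking ranks in the resolution gives $\gcd(c,x,y)=1$.

We next check that $\mu_3$ acts on $M$ by a nontrivial character. Let $r_i$ and $s_i$ be the rank and slope of $F_i$. Since $F_i$ is simple, $\mu_3$ acts on it by a character. Since $3\nmid r_i$, taking determinants identifies this character with $s_i$ modulo $3$, up to a sign independent of $i$. By Riemann--Roch,
\[
3r=\chi(F_1,F_2)-\chi(F_2,F_1)=3r_1r_2(s_2-s_1).
\]
So $s_2-s_1=r/(r_1r_2)$ is nonzero modulo $3$, as required.

Suppose $c>0$, and let $C:=\C^c$. Consider pairs
\[
\varphi\in\Hom(F_1\otimes A,F_2\otimes B)=R,\qquad \psi\in\Hom(F_1\otimes A,F_3\otimes C).
\]
Let $\Omega$ be the open set of pairs that define an injective map with torsion-free cokernel. Such a cokernel is the ideal sheaf $\cI$ of a scheme of length $n$. By Theorem \ref{thm:CHW}, the resulting $\SL_3$-equivariant map $\Omega\to\Hilb^n(\PP^2)$ is dominant.

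We have $\Hom(F_i,F_1)=\Ext^1(F_i,F_1)=0$ for $i=2,3$, so an isomorphism of cokernels lifts uniquely to the resolutions. Hence the fibers of our map are the orbits of
\[
\Hom(F_2\otimes B,F_3\otimes C)\rtimes\bigl(\GL(A)\times\GL(B)\times\GL(C)\bigr).
\]
The first factor acts by $\psi\mapsto\psi+\nu\varphi$. So the orbit of $\psi$ under this factor is a linear map from $C^\vee$ to
\[
\cH_\varphi:=\operatorname{coker}\bigl(\Hom(F_2\otimes B,F_3)\to\Hom(F_1\otimes A,F_3)\bigr).
\]
The bundle $F_3$ is stable of negative slope, so $\Hom(\cI,F_3)=H^0(F_3)=0$. Applying $\Hom(-,F_3)$ to \eqref{eq:res+}, we see that on $\Omega$ both the displayed map and $C^\vee\to\cH_\varphi$ are injective. Thus the spaces $\cH_\varphi$ form an equivariant vector bundle $\cH$ on a dense open subset of $R$. Its rank is $h$ by \eqref{eq:h+}, and its weight has first coordinate $-1$. Dividing by $\GL(C)$ leaves $\Gr(c,\cH)$, and dividing further by $\Gamma$ gives $\cM_n$.

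If $c<0$, let $C:=\C^{|c|}$ and take $\psi\in\Hom(F_0\otimes C,F_2\otimes B)$ instead. Isomorphisms again lift uniquely, since $\Hom(F_2,F_i)=\Ext^1(F_2,F_i)=0$ for $i=0,1$. Now $\psi$ is taken modulo $\psi\mapsto\psi+\varphi\nu$, and so it defines a map from $C$ to
\[
\cH_\varphi:=\operatorname{coker}\bigl(\Hom(F_0,F_1\otimes A)\to\Hom(F_0,F_2\otimes B)\bigr).
\]
Both maps are injective on $\Omega$, by left exactness of $\Hom(F_0,-)$. The rank of $\cH$ is $h$ by \eqref{eq:h-}, and its weight has first coordinate $1$. We conclude as before.
\end{proof}

\section{Rational Severi--Brauer varieties}\label{sec:SB}

It remains to prove Proposition \ref{prop:SB}. For a free triple $\tau$, a primitive character $\theta$, and a multiple $m$ of $\ind\beta(\theta)$, write $S(\tau,\theta,m)$ for the Severi--Brauer variety of class $\beta(\theta)$ and degree $m$. By \eqref{eq:index}, the degrees $3x$ and $3y$ are always allowed. We regard $S(\tau,\theta,m)$ as a complex variety up to birational equivalence. As such it has dimension $D+m-8$. By Lemma \ref{lem:twisted}, it does not change when $\theta$ is replaced by $-\theta$, and increasing $m$ multiplies it by an affine space.

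We need four lemmas. The first is the castling transformation \cite{SK}.

\begin{lemma}\label{lem:castling}
Let $\tau=(M,x,y)$ have $D>0$, and let $\tau'$ be $(M,y,x)$ or $(M^\vee,Nx-y,x)$. Then $\tau$ is free if and only if $\tau'$ is. In that case the two triples have the same field $K$ and the same set of classes $\beta(\theta)$ with $\theta$ primitive.
\end{lemma}

\begin{lemma}\label{lem:free}
A reduced triple with $x,y\ge9$ is free.
\end{lemma}

The third lemma is the inductive step, and the fourth is the base case.

\begin{lemma}\label{lem:step}
Suppose $\tau=(M,x,y)$ and $\tau'=(M,x,y-3)$ are free, and $y-3< Nx$. For every primitive $\theta$ there is a primitive $\theta'$ such that
\[
S(\tau,\theta,3y)\sim S\bigl(\tau',\theta',3(Nx-y+3)\bigr).
\]
\end{lemma}

\begin{lemma}\label{lem:base}
If $\tau$ is free and $x,y\le11$, then $S(\tau,\theta,3y)\times\Aff^{260}$ is rational for every primitive $\theta$.
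\end{lemma}

\subsection*{Idea of the proof of Proposition \ref{prop:SB}}
Each use of Lemma \ref{lem:step} shrinks the base and enlarges the Severi--Brauer variety, and the surplus splits off as an affine space. By the time we reach the base case, we have collected more than the $260$ variables it needs.

\begin{proof}[Proof of Proposition \ref{prop:SB}, assuming the four lemmas]
Let $\tau$ be any triple with $D>16N^2$. By Lemma \ref{lem:reduced}, the moves of Lemma \ref{lem:castling} take $\tau$ to a reduced triple, which has $x,y\ge9$ by \eqref{eq:reduced}. So $\tau$ is free by Lemma \ref{lem:free}.

\smallskip
\noindent\emph{Claim. If $D\ge52N^2$, then $S(\tau,\theta,m)$ is rational for every primitive $\theta$ and every allowed degree $m\ge3\max(x,y)$.}

\smallskip
By Lemmas \ref{lem:reduced} and \ref{lem:castling}, we may assume that $\tau$ is reduced, that $9\le x\le y$, and that $m=3y$. Suppose $y\ge12$. Then $(M,x,y-3)$ is again reduced, because $2x\le2y\le3(y-3)$, and its entries are at least $9$. So it is free. Moreover $Nx-y+3\ge y\ge\max(x,y-3)$. Lemma \ref{lem:step} therefore shows that $S(\tau,\theta,3y)$ is birational to the product of an affine space and
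\[
S\bigl((M,x,y-3),\,\theta',\,3\max(x,y-3)\bigr).
\]
We repeat this, exchanging the two entries when necessary. We arrive at
\[
S(\tau,\theta,3y)\sim S(\tau_0,\theta_0,3y_0)\times\Aff^e,\qquad \tau_0=(M,x_0,y_0),\quad 9\le x_0\le y_0\le11 .
\]
The value of $D$ for $\tau_0$ is at most $121N-162$. Comparing dimensions gives
\[
e\ge52N^2-121N+162\ge260 .
\]
The claim now follows from Lemma \ref{lem:base}.

\smallskip
Finally, let $D\ge200N^2$. We may assume $\tau$ is reduced, and this time we arrange that $y\le x$. By \eqref{eq:reduced}, we have $29\le y\le\sqrt D$ and $3Nx\le18D/y$. The value of $D$ for $\tau':=(M,x,y-3)$ is
\[
D-3Nx+6y-9\ge\tfrac{11}{29}D\ge52N^2 .
\]
So $\tau'$ is free and the claim applies to it. Since $Nx-y+3\ge x$, Lemma \ref{lem:step} and the claim show that $S(\tau,\theta,3y)$ is rational. Its degree is at most $3\sqrt D$.
\end{proof}

We prove Lemmas \ref{lem:castling}, \ref{lem:step} and \ref{lem:base} here, and Lemma \ref{lem:free} in the next section.

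\begin{proof}[Proof of Lemma \ref{lem:castling}]
For $(M,y,x)$, replace $(A,B)$ by $(B^\vee,A^\vee)$. This does not change $R$.

For the other move, let $B':=\C^{Nx-y}$. The Grassmannian $\Gr(Nx-y,M^\vee\otimes A)$ is the quotient of the surjections $M^\vee\otimes A\to B$ by the free action of $\GL(B)$. It is also the quotient of the injections $B'\to M^\vee\otimes A$ by the free action of $\GL(B')$. These are dense open subsets of the spaces $R$ for $\tau$ and for $\tau'$. So for both triples, the generic stabilizer and the field $K$ are those of $\GL(A)\times\SL_3$ acting on this Grassmannian, and $Z$ corresponds to the center of that group. For both triples, the primitive classes are those of the bundles $A\otimes U$ and their duals, with $U\in\{\C,V,V^\vee\}$.
\end{proof}

In the next two proofs we may assume $\theta=(1,j)$. Choose a three-dimensional representation $U$ of $\SL_3$ such that $\Hom(U,B)$ has weight $\theta$. By \eqref{eq:descent1},
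\begin{equation}\label{eq:model}
S(\tau,\theta,3y)\sim\bigl(R\oplus\Hom(U,B)\bigr)/\Gamma .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:step}]
Let $R'$, $\Gamma'$ and $B'$ be the objects attached to $\tau'$. The injections form a dense orbit in $\Hom(U,B)$. Write $B=U\oplus B'$. The stabilizer in $\Gamma$ of the inclusion of $U$ is $P=\Hom(B',U)\rtimes\Gamma'$, where $\SL_3$ now acts on $B$ through $U$. Hence the right side of \eqref{eq:model} is birational to $R/P$.

An element of $R$ is a pair of maps
\[
T':M^\vee\otimes A\to B',\qquad T'':M^\vee\otimes A\to U,
\]
and $\nu\in\Hom(B',U)$ acts by $T''\mapsto T''+\nu T'$. Over the open set of $R'$ where $T'$ is surjective, the quotient by this action is the vector bundle $\cE:=\Hom(\ker T',U)$. So $R/P\sim\cE/\Gamma'$. The bundle $\cE$ has rank $3(Nx-y+3)$, and its weight $\theta'$ has first coordinate $-1$. We conclude by \eqref{eq:descent1}.
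\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:base}]
Let $\kappa\subset Z$ be the kernel of $\theta$. It projects isomorphically onto the center of $\SL_3$. The group $\overline\Gamma:=\Gamma/\kappa$ acts generically freely on the vector space $Q:=R\oplus\Hom(U,B)$. By \eqref{eq:model}, we must show that $(Q/\overline\Gamma)\times\Aff^{260}$ is rational.

Suppose first that one of the characters $\det_A$, $\det_B$ of $\Gamma$ is nontrivial on $\kappa$. Let $L\supset\C$ be a field. The composite
\[
H^1(L,\overline\Gamma)\to H^2(L,\kappa)\to H^2(L,\mathbb G_m)
\]
induced by this character is trivial, because the character is defined on all of $\Gamma$. The second map is injective by Hilbert's Theorem 90. So every $\overline\Gamma$-torsor over $L$ lifts to $\Gamma$, and is therefore trivial. It follows that $Q\sim(Q/\overline\Gamma)\times\overline\Gamma$. The connected linear group $\overline\Gamma$ is a rational variety of dimension at most $250$, so we are done in this case.

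Suppose now that both determinants are trivial on $\kappa$. Then either $\kappa$ acts trivially on $A$, or $3\mid x$. In both cases there is an $x$-dimensional representation $U_A$ of $\SL_3$ on which $\kappa$ acts by the same character as on $A$. Choose $U_B$ in the same way. Then
\[
Q_0:=\Hom(U_A,A)\oplus\Hom(U_B,B)\oplus\End(V)^{\oplus2}
\]
is a representation of $\overline\Gamma$ of dimension at most $260$. The pairs of isomorphisms form a dense orbit in the first two summands, with stabilizer $\PGL_3$. So $Q_0$ is generically free, and $Q_0/\overline\Gamma\sim\End(V)^{\oplus2}/\PGL_3$. This variety is rational by a theorem of Formanek \cite{Fo}. By the no-name lemma,
\[
(Q/\overline\Gamma)\times\Aff^{\dim Q_0}\sim(Q\oplus Q_0)/\overline\Gamma\sim(Q_0/\overline\Gamma)\times\Aff^{\dim Q},
\]
which finishes the proof.
\end{proof}

\section{Generic freeness}\label{sec:free}

\subsection*{Idea of the proof of Lemma \ref{lem:free}}
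We compare the codimension of the fixed space of a group element with the dimension of its conjugacy class, a method that goes back to \cite{AVE}. We write both numbers as integrals of characters, so that one inequality handles semisimple and unipotent elements together.

\begin{proof}[Proof of Lemma \ref{lem:free}]
We may assume $x\le y$. The vector $(x,y)$ lies in the fundamental region of the Kronecker quiver with $N$ arrows, and $D\ge Nxy/6>0$. By \cite{Kac}, a general element of $R$ has only scalar endomorphisms as a representation of this quiver. So the elements of its stabilizer whose third component is central all lie in $Z$.

Call $\sigma\in\Gamma$ \emph{relevant} if it is semisimple or unipotent and its third component is not central. By the Jordan decomposition, it is enough to show that no relevant element fixes a general point of $R$. Let $\mathfrak g=\End A\oplus\End B\oplus\mathfrak{sl}_3$ be the Lie algebra of $\Gamma$. Up to conjugacy, there are only finitely many possibilities for the pair of fixed spaces $(R^\sigma,\mathfrak g^\sigma)$. The set $\Gamma\cdot R^\sigma$ has dimension at most $\dim R^\sigma+\dim\mathfrak g-\dim\mathfrak g^\sigma$. So it is enough to prove, for each relevant $\sigma$, that
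\[
\delta:=(\dim R-\dim R^\sigma)-(\dim\mathfrak g-\dim\mathfrak g^\sigma)>0 .
\]

There is a probability measure $\omega$ on a compact subgroup of $\Gamma$ such that
\begin{equation}\label{eq:measure}
\dim E^\sigma=\int\operatorname{tr}_E\,d\omega
\end{equation}
for every representation $E$ of $\Gamma$. If $\sigma$ is semisimple, take Haar measure on the maximal compact subgroup of the Zariski closure of $\langle\sigma\rangle$. If $\sigma$ is unipotent, use the Jacobson--Morozov theorem to write it as the image of a unipotent element under a homomorphism $\SL_2\to\Gamma$. Then $\dim E^\sigma$ is the sum of the multiplicities of the weights $0$ and $1$. So we may take the image of the measure $(1+\cos\phi)\,d\phi/2\pi$ on the circle $\{\operatorname{diag}(e^{i\phi},e^{-i\phi})\}$.

On this compact subgroup, define functions $p,q\in[0,1]$ and $\eta\in[0,N]$ by
\[
|\operatorname{tr}_A|=px,\qquad|\operatorname{tr}_B|=qy,\qquad|\operatorname{tr}_M|=N-\eta .
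\]
Apply \eqref{eq:measure} to $R$, $\End A$ and $\End B$. Using $x^2\le xy$ and $y^2\le Nxy/2$, we get
\begin{align*}
\delta+8&\ge\int\Bigl[Nxy-(N-\eta)\,pq\,xy-x^2(1-p^2)-y^2(1-q^2)\Bigr]d\omega\\
&\ge xy\int\Bigl[\bigl(\tfrac N2-1\bigr)(1-p^2)+\tfrac N2(p-q)^2+\eta\,pq\Bigr]d\omega .
\end{align*}
We have $\frac N2-1\ge\frac\eta6$ and $\frac N2\ge\frac\eta2$. So the last integrand is at least
\[
\eta\Bigl(\frac{1-p^2}6+\frac{(p-q)^2}2+pq\Bigr)=\frac\eta6\,(1+2p^2+3q^2)\ge\frac\eta6 .
\]

Since $\PGL_3$ is simple and $M$ is nontrivial, $\sigma$ does not act on $M$ as a scalar. Its centralizer in $\End M$ therefore has dimension at most $(N-1)^2+1$. By Cauchy--Schwarz and \eqref{eq:measure},
\[
\int(N-\eta)\,d\omega\le\sqrt{\dim(\End M)^\sigma}\le\sqrt{(N-1)^2+1}\le N-\tfrac34,
\]
where the last step uses $N\ge3$. Hence $\int\eta\,d\omega\ge\frac34$, and $\delta\ge xy/8-8>0$ because $xy\ge81$.
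\end{proof}

This completes the proof of Proposition \ref{prop:SB}, and with it the proofs of Theorems \ref{thm:criterion}, \ref{thm:density} and \ref{thm:explicit}.

\section{Further questions}\label{sec:questions}

The two hypotheses of Theorem \ref{thm:criterion} exclude two different situations. When $c=0$, the Hilbert scheme is itself birational to a moduli space of Kronecker modules, and there are no fibers to absorb the extra variables. The triangular numbers are the first examples.

\begin{question}
Is $\cM_n$ rational when $n=\binom{d+2}2$? Equivalently, is the quotient of $\C^3\otimes\C^{d+1}\otimes\C^{d+2}$ by $\GL_3\times\GL_{d+1}\times\GL_{d+2}$ rational?
\end{question}

When $D$ is small, the fibers are large, but $\PGL_3$ need not act generically freely on the base.

\begin{question}
Is $\cM_n$ rational for every sufficiently large $n$ with $c\ne0$?
\end{question}

Finally, our fibration exists because the ideal of points in the plane has a resolution with only two terms. This is no longer true in higher dimensions.

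\begin{question}
For fixed $s\ge3$, is $\Sym^n(\PP^s)/\PGL_{s+1}$ rational for infinitely many $n$?
\end{question}

\end{document}
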